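\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\ka}{\kappa}
\newcommand{\OO}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Arg}{Arg}

\title{The massive Thirring model at every subcritical coupling:\\
fermionic Schwinger functions and Osterwalder--Schrader axioms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the Schwinger functions of the fermion field of the massive Thirring model on the whole plane, for any mass and any coupling at which the mass term is relevant. In sine-Gordon units this is the full range $0<\beta<8\pi$. The construction of Benfatto, Falco and Mastropietro covers a small neighbourhood of the free point $\beta=4\pi$. We define the model as the mass perturbation of the Johnson--Klaiber solution, written as an order--disorder functional integral, and remove both cutoffs without passing to subsequences. The limit satisfies all the Osterwalder--Schrader axioms, including linear growth and clustering, and has the Johnson--Klaiber solution as its massless and short distance limit.
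\end{abstract}

\section{Introduction and main result}

\subsection{Historical introduction}

The Thirring model \cite{T} describes a Dirac field in two dimensions with a local current--current interaction. Its coupling is conveniently measured by the scaling dimension $\ka$ of $\bar\psi\psi$ in the massless theory. Free fermions have $\ka=1$, and a mass term is a relevant perturbation exactly when $\ka<2$. One therefore expects a massive theory for every $\ka\in(0,2)$. We first recall how far the various approaches reach.

\medskip\noindent{\it Exact solution.}
At zero mass the $n$-point functions were found by Johnson \cite{J} and Klaiber \cite{K}, and their positivity is proved in \cite{CRW}. In terms of Johnson's coupling $\lambda$, counted positive when attractive, $\ka=(4\pi-\lambda)/(4\pi+\lambda)$. Thus $0<\ka<2$ means $-4\pi/3<\lambda<4\pi$. Coleman \cite{C} expanded in the mass around this solution and recognized the series of the sine-Gordon model at $\beta=4\pi\ka$.

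\medskip\noindent{\it Fermionic functional integral.}
Benfatto, Falco and Mastropietro \cite{BFM1} constructed the massive model from a Grassmann integral. They verified the Osterwalder--Schrader (OS) axioms and controlled the massless limit. In \cite{BFM2} they recovered the explicit massless functions from that integral, and proved Coleman's equivalence for a small mass term confined to a bounded region. Both papers expand in the coupling and need $|\ka-1|$ small.

\medskip\noindent{\it Bosonization of the neutral sector.}
More is known about the sine-Gordon field, which describes currents and densities but not the fermion itself. For $\ka<1$, stability is due to Fr\"ohlich \cite{F}, and thermodynamic limits were obtained from correlation inequalities in \cite{P,FP}. At $\ka=1$ the whole-plane model is constructed in \cite{BW}, and its fractional charge correlations in \cite{BMW}. For $1\le\ka<2$ the ultraviolet problem in finite volume was studied in \cite{BGN,NRS,DH,Me}. The finite volume measure is now available for all $\ka<2$ \cite{Pe,BRV}; the hypotheses of \cite{BRV} exclude an interaction that reaches a Dirichlet boundary, and correlation functions are left there to future work. A recent preprint \cite{B} treats the local bosonic fields at the endpoint $\ka=2$.

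\medskip\noindent{\it Order--disorder integral.}
Mandelstam \cite{Ma} wrote the fermion as the product of an exponential of the boson and an operator creating a kink. Fr\"ohlich and Marchetti \cite{FM} developed the Euclidean form of this idea, in which a fermion is a vortex carrying half a unit of electric charge. We start from this representation and remove the cutoffs for all $\ka\in(0,2)$. To our knowledge, the fermionic Schwinger functions of the massive model on the plane had not been constructed outside the perturbative regime of \cite{BFM1}.

\subsection{The model with cutoffs}

Throughout the paper $0<\ka<2$ and
\[
\beta=4\pi\ka,\qquad \sigma=2-\ka,\qquad \eta=\frac{(1-\ka)^2}{2\ka}.
\]
We identify $(x_0,x_1)$ with $x_1+ix_0$, so that time reflection is complex conjugation.

A {\it list} is a sequence $X=(x_j,e_j,m_j)_{j=1}^n$ with distinct points $x_j$ and $e_j,m_j=\pm1$. Its $j$-th entry stands for the Weyl field of fermion number $m_j$ and chirality $\omega_j=e_jm_j$. The list is {\it neutral} if $\sum m_j=0$. Schwinger functions of other lists are zero by definition. For a neutral list $q=\frac12\sum e_j$ is an integer, and we put
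\begin{equation}\label{Phi}
\Phi(X)=i^{q^2}(-1)^{\#\{j<l:\ \omega_j=-1,\ \omega_l=1\}}
\prod_{j<l}|x_j-x_l|^{\frac{m_jm_l}{2\ka}}
\Big(\frac{x_j-x_l}{|x_j-x_l|}\Big)^{\frac{e_jm_l+e_lm_j}2}.
\end{equation}
The last exponent is $\pm1$ for equal chiralities and $0$ otherwise. The number of entries of either chirality has the parity of $q$. Up to a constant normalization of the field components, the Johnson--Klaiber functions are
\begin{equation}\label{S0}
S_0(X)=\Phi(X)\,c^0(X),\qquad c^0(X)=\delta_{q,0}\prod_{j<l}|x_j-x_l|^{\ka e_je_l/2}.
\end{equation}

The mass term is the sum of two chiral densities, labelled by $e=\pm1$. To insert one at $y$, append $(y',e,1),(y,e,-1)$ to the list, multiply by $-ie|y'-y|^{(1/\ka-\ka)/2}$ and let $y'\to y$. In \eqref{S0} this replaces $\delta_{q,0}$ by $\delta_{q+e,0}$ and produces the factor
\begin{equation}\label{ins}
e^{ie\Theta_X(y)}\prod_j|y-x_j|^{\ka ee_j},\qquad
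\Theta_X(y)=\sum_jm_j\arg(y-x_j)\in\R/2\pi\Z .
\end{equation}
Two insertions $(y,e)$ and $(\tilde y,\tilde e)$ interact through $|y-\tilde y|^{2\ka e\tilde e}$. We now sum over these insertions, with cutoffs.

Let $Q$ be an open square containing the points, and let $G_Q$ be the inverse of $-\Delta$ on $Q$ with Dirichlet conditions. Let $\f$ be the centred Gaussian field with covariance $\beta G_Q$, extended by zero. Fix a smooth radial probability density $\rho$ supported in the unit disc. Write $f^\e$ for the convolution of $f$ with $\e^{-2}\rho(\cdot/\e)$, and set $\log\bar\e=\log\e+\iint\rho(x)\rho(y)\log|x-y|$. For a mass parameter $\mu\ge0$ define
\begin{equation}\label{VO}
V(\phi)=2\mu\bar\e^{-\ka}\int_{\R^2}g(y)\big(1-\cos\phi(y)\big)dy,\qquad
\OO(\phi)=\prod_{j=1}^n\bar\e^{-\ka/4}e^{ie_j\phi(x_j)/2}.
\end{equation}
Here $g=1$; other weights $0\le g\le1$ appear only in proofs.

A smooth real function $h$ is {\it admissible} if it tends to zero at infinity and $h+\Theta_X=0$ mod $2\pi$ outside a compact subset of $Q$. Such functions exist for neutral $X$, since outside the convex hull of the points $\Theta_X$ has a harmonic branch that vanishes at infinity. With $T_h(\f)=\exp\{\beta^{-1}(\f(\Delta h)-\frac12\|\nabla h\|_2^2)\}$, set
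\begin{equation}\label{W}
S_{Q,\e}(X)=\Phi(X)W_{Q,\e}(X),\qquad
W_{Q,\e}(X)=\frac{\E\big[T_h(\f)\,\OO(\f^\e+h^\e)\,e^{-V(\f^\e+h^\e+\Theta_X)}\big]}{\E\big[e^{-V(\f^\e)}\big]} .
\end{equation}
The numerator is an integral over angles $\f+h+\Theta_X$ that have vortices at the $x_j$ and vanish outside $Q$. The fermion current is the rotated gradient of this angle, so no current crosses $\partial Q$. If one expands in $\mu$ and removes the cutoffs at fixed insertion points, the Gaussian integrals give precisely \eqref{S0} and \eqref{ins}. Hence \eqref{W} is a regularization of Coleman's mass series.

\begin{theorem}\label{t1}
For every $0<\ka<2$ and $\mu\ge0$ the following statements hold.
\begin{enumerate}
\item For each list $X$ the limit
\[
S_\mu(X)=\lim_{Q\uparrow\R^2}\lim_{\e\to0}S_{Q,\e}(X)
\]
exists. It does not depend on $\rho$ or on the sequence of squares. With $\delta_X=\min(1,\min_{j\ne l}|x_j-x_l|)$ and $C=C(\ka,\mu)$,
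\begin{equation}\label{bound}
|S_\mu(X)|\le C^n\,\delta_X^{-n(1+\eta)/2}.
\end{equation}
\item The functions $S_\mu$ satisfy the OS axioms for a spinor field: linear growth, Euclidean covariance, reflection positivity, antisymmetry and clustering.
\item For $\ell>0$,
\[
\ell^{n(1+\eta)/2}S_\mu(\ell X)=S_{\mu\ell^{\sigma}}(X),\qquad\text{and}\qquad \lim_{\mu\to0}S_\mu(X)=S_0(X).
\]
In particular, the modulus of the two-point function of equal chiralities is asymptotic to $|x-y|^{-1-\eta}$ as $x\to y$.
\item If $\mu>0$, then $S_\mu\ne S_0$. If $\ka\ne1$, then $S_\mu$ does not obey Wick's rule.
\end{enumerate}
\end{theorem}

By the reconstruction theorem \cite{OS1,OS2}, item 2 yields a Wightman theory of a Dirac field with a unique vacuum.

\medskip\noindent{\it Remark.}
Theorem \ref{t1} extends four conclusions of \cite[Theorem 1]{BFM1} to the whole subcritical range: existence of the fermionic functions, the axioms, the short distance singularity and the massless limit. It does not extend the large distance bound or the current insertions treated there, and we do not prove a mass gap. Our regularization also differs from that of \cite{BFM1}, and we do not prove that the two limits agree when $\mu>0$ and $|\ka-1|$ is small.

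\subsection{Comparison of volumes and ultraviolet limit}

The definitions above make sense when $Q$ is a finite union of squares with disjoint closures, each containing a neutral sublist. We call such a union a {\it domain}. Let $Z(\vt)=\E e^{-V(\f^\e+\vt)}$, and let $\la\cdot\ra_\vt$ be the corresponding normalized expectation. We call $\vt$ the {\it twist}.

The function $h_Q=h+G_Q\Delta h$ is Lipschitz, is harmonic in $Q$, and does not depend on the choice of $h$. The Cameron--Martin formula removes $T_h$ and replaces $h$ by $h_Q$. With $\vt_Q=h_Q^\e+\Theta_X$ we get
\begin{equation}\label{WD}
W_{Q,\e}=D_{Q,\e}\,\la\OO(\f^\e+h_Q^\e)\ra_{\vt_Q},\qquad
D_{Q,\e}=e^{-\|\nabla h_Q\|^2/2\beta}\,\frac{Z(\vt_Q)}{Z(0)} .
\end{equation}
We also put $c_{Q,\e}=\la\OO(\f^\e)\ra_0$. The pure disorder function $D$ is defined for any integer charges $m_j$ of sum zero. The pure order function $c$ needs no neutrality.

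The complex quantity $W$ is not monotone in the volume, but its variation is controlled by those of $c$ and $D$, which are.

\begin{theorem}\label{t2}
Fix $\e$ and omit it from the notation. Then $0<D_Q\le1$ and $|W_Q|\le D_Qc_Q$. If $Q$ grows, or $\mu g$ decreases pointwise, then $D_Q$ increases and $c_Q$ decreases. For domains $Q\subset Q'$,
\begin{equation}\label{var}
|W_Q-W_{Q'}|\le(c_Q-c_{Q'})+3c_Q(D_{Q'}-D_Q).
\end{equation}
\end{theorem}

\begin{theorem}\label{t3}
Let $Q$ be a square of side at least $1$, and let $\vt$ be $0$ or $\vt_Q$. Let $\OO$ be built on any $n\ge0$ distinct points of $Q$, and let the weights $g_\e$ converge almost everywhere to $g$. Then
\begin{equation}\label{ratio}
Z(0)^{-1}\,\E\big[\OO(\f^\e)e^{-V(\f^\e+\vt)}\big]
\end{equation}
converges as $\e\to0$. The limit depends neither on $\rho$ nor on the approximation of $g$. It is continuous at $\mu=0$, and it is strictly positive if $n=0$.
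\end{theorem}

Theorem \ref{t2} is proved in \S\ref{s2}, Theorem \ref{t3} in \S\ref{s3}, and items 1, 3 and 4 of Theorem \ref{t1} in \S\ref{s4}. The axioms are verified in Appendix \ref{sA}.

Several ingredients of \S\ref{s3} are borrowed. The continuous flow of effective potentials is that of \cite{BK}. Its truncation, combined with Girsanov's theorem, follows \cite{LRV,GM}. The gains from charge and from evenness are those used in \cite{DH,Me,BRV}. The new point is that correlation inequalities dispose of the large fields. This is what allows vortices, half charges and the boundary to be treated together.

\section{Correlation inequalities}\label{s2}

\subsection{Duplication}

In this subsection $\phi$ is any centred continuous Gaussian field, $J$ is a finite positive measure, and $Z(\vt)=\E\exp\int\cos(\phi+\vt)dJ$ for real measurable $\vt$. This covers \eqref{VO}, where the constant term cancels in all ratios. The variables $L,L'$ are centred and jointly Gaussian with $\phi$, and a semicolon denotes covariance.

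\begin{lemma}\label{l1}
Let $A=\cos(L+\theta)$, $B=\cos(L'+\theta')$, $A_0=\cos L$ and $B_0=\cos L'$. Then
\begin{enumerate}
\item[(a)] $Z(\vt)\la e^L\ra_\vt\le Z(0)e^{\E L^2/2}$; in particular $Z(\vt)\le Z(0)$;
\item[(b)] $|\la e^{iL}\ra_\vt|\le\la A_0\ra_0$ and $\la A_0;B_0\ra_0\ge0$;
\item[(c)] $|\la A;B\ra_\vt|\le\la A_0;B_0\ra_0+2\la A_0\ra_0\big(\la B_0\ra_0-\la B\ra_\vt\big)$;
\item[(d)] $Z(\vt+\vt')Z(\vt-\vt')Z(0)^2\ge Z(\vt)^2Z(\vt')^2$.
\end{enumerate}
\end{lemma}

Part (a) is the Gaussian domination of \cite{FP}. Parts (b) and (c) come from the inequalities of Ginibre \cite{G} and of Messager, Miracle-Sol\'e and Pfister \cite{MMP}. Part (d) adapts an inequality for lattice Gaussians, and its proof, from Regev and Stephens-Davidowitz \cite{RS}.

\begin{proof}
Expand $Z(\vt)$ in powers of $J$. Each term is a phase times a positive Gaussian characteristic function, so $Z(\vt)\le Z(0)$. The factor $e^{L-\E L^2/2}$ only shifts $\vt$, which gives (a).

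Let $\phi'$ be an independent copy of $\phi$, together with copies of all linear variables. Then $u=(\phi+\phi')/2$ and $v=(\phi-\phi')/2$ are independent and equally distributed, and
\begin{align*}
\cos L(\phi')+\cos(L(\phi)+\theta)&=2\cos(L(u)+\tfrac\theta2)\cos(L(v)+\tfrac\theta2),\\
\cos L(\phi')-\cos(L(\phi)+\theta)&=2\sin(L(u)+\tfrac\theta2)\sin(L(v)+\tfrac\theta2).
\end{align*}
Give $\phi$ the weight with twist $\vt$ and $\phi'$ the weight with twist $0$, and expand the product of the weights by the first identity. Any product of the left hand sides then has as its expectation a sum of integrals of squares, which is nonnegative. One factor gives the first claim in (b). Two factors give
\[
\la A_0;B_0\ra_0\pm\la A;B\ra_\vt+\big(\la A_0\ra_0\mp\la A\ra_\vt\big)\big(\la B_0\ra_0-\la B\ra_\vt\big)\ge0 .
\]
This implies (c). For $\vt=\theta=\theta'=0$ it gives the second claim in (b).

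Finally, let $\Psi(f)\in\bigoplus_kL^2((2J)^{\otimes k}/k!)$ have components $\E\prod_{l\le k}\cos(u(y_l)+f(y_l))$. The same expansion shows that $Z(\vt)Z(\vt')$ is the scalar product of $\Psi(\frac{\vt+\vt'}2)$ and $\Psi(\frac{\vt-\vt'}2)$. In particular $\|\Psi(f/2)\|^2=Z(f)Z(0)$, and (d) is the Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

The bounds on $D_Q$ and $W_Q$ follow from \eqref{WD} and Lemma \ref{l1}(a),(b). Monotonicity in $\mu g$ follows from (b) by differentiating $\log D_Q$ and $c_Q$.

Let $Q\subset Q'$, and use in both domains a function $h$ admissible for $Q$. Write $\f_{Q'}=\f_Q+\sum_k\xi_kf_k$. Here the $\xi_k$ are independent standard Gaussians, and the $f_k$ form a suitably normalized orthogonal basis of $H_0^1(Q')\ominus H^1_0(Q)$. We remove the $\xi_k$ one at a time, by inserting $e^{-t\xi_k^2/2}$ in every Gaussian integral and letting $t$ go from $0$ to $\infty$.

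At each $t$ the Gaussian measure is centred. Removing $T_h$ by a shift changes the twist and adds constants to the linear variables, so Lemma \ref{l1} applies. Since $-x^2/2=\lim_{b\to0}b^{-2}(\cos bx-1)$, it applies also to $B_0=-\xi_k^2/2$ and to its shifted version $B$. With a dot for $d/dt$, we obtain
\[
\dot c\ge0,\qquad -\dot D/D=\la B_0\ra_0-\la B\ra_\vt\ge0,\qquad
\Big|\frac{d}{dt}\frac WD\Big|\le\dot c+2c\,\frac{|\dot D|}{D}.
\]
The last bound is (c), optimized over $\theta$. Hence $|\dot W|\le D\dot c+3c|\dot D|$.

As more modes are removed, $\f^\e$ and $\f(\Delta h)$ converge in mean square to the corresponding variables for $Q$. At fixed $\e$ the functions $V$ and $\OO$ are bounded, so $c,D,W$ converge to $c_Q,D_Q,W_Q$. Along the whole path $D\le D_{Q'}\le1$ and $c\le c_Q$. Integration gives \eqref{var}. \qed

\section{Removal of the ultraviolet cutoff}\label{s3}

Let $\alpha=\ka/2<1$ and $s_0=\e/2$. Let $\Omega$ be the open $\e$-neighbourhood of $Q$. Let $\Lambda$ be a fixed disc containing the unit neighbourhoods of $\Omega\cap\operatorname{supp}g_\e$ and of the points of $\OO$. We write $|\phi|_\alpha$ for the $\alpha$-H\"older seminorm on $\Lambda$. Constants do not depend on $\e$ or on the scales.

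We use two properties of the twist. Its gradient is at most $C(1+1/u)$ at distance $u$ from the vortices. Near $\partial\Omega$ it has a Lipschitz real lift that vanishes outside $\Omega$.

\subsection{Scale decomposition}

Take a smooth real radial function $\gamma$, supported in the unit disc, with $\|\gamma\|_2^2=2\ka$. Plancherel's formula gives $\int_0^\infty s\,\hat\gamma(sp)^2ds=\beta/p^2$. For $x,w\in Q$ and $s\le1$ put
\[
\gamma^0_s(x,w)=\sum_T\det(T)\,\gamma\big((Tx-w)/s\big),
\]
where $T$ runs over the group generated by the reflections in the sides of $Q$. Set $\gamma_s^0=0$ for $x\notin Q$. This is the kernel of $s^2\hat\gamma(s\sqrt{-\Delta})$ with Dirichlet conditions. Therefore
\[
\f=\f_*+\int_0^1\!\!\int_Q\gamma_s^0(\cdot,w)\,d\xi(s,w),
\]
where $\xi$ is a white noise of intensity $s^{-3}ds\,dw$ and $\f_*$ is independent of $\xi$. The covariance of $\f_*$ has eigenvalues at most $Cp^{-2}(1+p^2)^{-2}$. Summing over the sine eigenfunctions gives $\E|\nabla\f_*|^2\le C$, uniformly in $Q$.

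For $s\ge\e$ let $\gamma_s(\cdot,w)$ be the mollification of $\gamma_s^0(\cdot,w)$. For $s<\e$ the mollified kernel has range $2\e$, size $O(s^2/\e^2)$ and gradient $O(s^2/\e^3)$. We relabel these scales by $t=s_0\,2^{s^2/\e^2}\in(s_0,\e)$ and absorb the change of intensity in the kernel, which multiplies it by $O(\e^2/s^2)$. The result is
\[
\f^\e=\phi_{s_0},\qquad \phi_r=\f_*^\e+\zeta_{r,1},\qquad
\zeta_{s,r}=\int_s^r\!\!\int\gamma_t(\cdot,w)\,d\xi(t,w),
\]
where, for all $s\in[s_0,1]$,
\begin{equation}\label{ker}
\gamma_s(\cdot,w)=0\ \text{ outside }B(w,4s)\cap\Omega,\qquad|\gamma_s|+s|\nabla\gamma_s|\le C .
\end{equation}
For $\e\le t\le\frac14\dist(y,\Omega^c)$ we have $t^{-2}\int\gamma_t(y,w)^2dw=2\ka+O(\e/t)$. Hence
\begin{equation}\label{vari}
\E\zeta_{s,r}(y)^2\ge2\ka\log\frac{\ell(y)}s-C,\qquad
\ell(y)=\min\big\{r,\max(s,\dist(y,\Omega^c))\big\}.
\end{equation}

Let $\nu$ be any positive measure on the noise such that $\int e^Ld\nu\le e^{\E L^2/2}$ for all linear $L$. Then, for all $\delta,N>0$,
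\begin{equation}\label{tail}
\nu\Big(\sup_{s/2\le t\le s}t^\alpha|\phi_t|_\alpha\ge\tfrac14s^{-\delta}\Big)\le C_{\delta,N}\,s^N,
\end{equation}
and the same holds with $\zeta_{t,r}$, $r\ge s$, in place of $\phi_t$. To prove this, take $\alpha<\alpha'<\min(1,\alpha+\delta/2)$. By \eqref{ker}, the increment of $\phi_t$ between $y$ and $y'$ has variance at most $C(|y-y'|/s)^{2\alpha'}$. For $\phi_t-\phi_{t'}$ there is an extra factor $|\log(t/t')|$. Under $\nu$ the moments of these increments obey Gaussian bounds. Kolmogorov's criterion, applied first in $y$ and then in $\log t$, bounds every moment of $\sup_ts^{\alpha'}|\phi_t|_\alpha$. Markov's inequality gives \eqref{tail}.

\subsection{Renormalization group at finite order}

Let $P_{s,r}F(\phi)=\E F(\phi+\zeta_{s,r})$. Let $\partial_{s,w}$ be the derivative in the direction $\gamma_s(\cdot,w)$, and put
\[
(F,F')_s=\int\partial_{s,w}F\,\partial_{s,w}F'\,\frac{dw}{s^2},\qquad
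\Delta_s=\int\partial_{s,w}^2\,\frac{dw}{s^2}.
\]
Let $\OO_j$ be the $j$-th factor of $\OO$. The terms of order $\mu^k$ in the effective potential and in the effective insertions are
\begin{align*}
V_r^{(1)}&=P_{s_0,r}V(\cdot+\vt),&
V_r^{(k)}&=-\frac12\sum_{l=1}^{k-1}\int_{s_0}^rP_{s,r}\big(V_s^{(l)},V_s^{(k-l)}\big)_s\frac{ds}s,\\
\OO_{j,r}^{(0)}&=P_{s_0,r}\OO_j,&
\OO_{j,r}^{(k)}&=-\sum_{l=1}^{k}\int_{s_0}^rP_{s,r}\big(V_s^{(l)},\OO_{j,s}^{(k-l)}\big)_s\frac{ds}s .
\end{align*}
A circle, as in $\mathring V_r^{(k)}$, marks the same object with $\vt=0$. All these functionals are integrals of trigonometric monomials of bounded degree, so they are entire in $\phi$.

For $B=B(w,Rs)$, let $[\phi]_{s,w}$ be $s^\alpha$ times the H\"older seminorm on $B$, and let $\|\phi\|_{s,w}=\sup_B|\phi|+[\phi]_{s,w}$. We write $K\prec_{s,w}A$ if $K$ depends only on $\phi|_B$ and
\[
|K(\phi)|\le CA\,(1+[\phi]_{s,w})^p\,e^{C\|\operatorname{Im}\phi\|_{s,w}}
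\]
for every complex H\"older function $\phi$ vanishing outside $\Omega$. The constants $R,C,p$ may grow with the order $k$. The relation is multiplicative. It implies $K\prec_{r,w'}A$ when $r\ge s$ and $|w-w'|\le Cr$. It has three further properties.
\begin{enumerate}
\item[(i)] A derivative of $K$ along $f_1,\dots,f_l$ obeys the same bound times $\prod\|f_i\|_{s,w}$. This is Cauchy's estimate.
\item[(ii)] $P_{s,r}K\prec_{s,w}A$. Indeed $\zeta_{s,r}$ is real, and $[\zeta_{s,r}]_{s,w}$ has bounded moments by \eqref{ker} and Kolmogorov's criterion.
\item[(iii)] Suppose that $\bar B\subset\Omega$ and that $K$ has charge $q$, that is, $K(\phi+b)=e^{iqb}K(\phi)$ for constant $b$. Then $P_{s,r}K\prec_{s,w}A\,(s/\ell(w))^{\ka q^2}$.
\end{enumerate}
For (iii), let $\mathcal C$ be the covariance of $\zeta=\zeta_{s,r}$. Extracting $e^{iq\zeta(w)}$ and shifting the contour gives
\[
P_{s,r}K(\phi)=e^{-q^2\mathcal C(w,w)/2}\,
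\E K\big(\phi+\zeta-\zeta(w)+iq[\mathcal C(\cdot,w)-\mathcal C(w,w)]\big).
\]
The imaginary shift has bounded norm because $|\nabla\mathcal C|\le C/s$. The prefactor is estimated by \eqref{vari}.

\begin{lemma}\label{l2}
For each $k$ there is $r_0>0$ such that, for $s_0\le r\le r_0$,
\begin{gather}
\partial_{r,w}V_r^{(k)}\prec_{r,w}\mu^kr^{k\sigma},\qquad
\OO_{j,r}^{(k)}\prec_{r,x_j}\mu^kr^{k\sigma-\ka/4},\label{b1}\\
|V_r^{(k)}(\phi)-\mathring V_r^{(k)}(0)|\le C\mu^kr^{k\sigma-2}(1+r^\alpha|\phi|_\alpha)^p\qquad(\phi\text{ real}).\label{b2}
\end{gather}
Moreover, fix $r$ and a complex H\"older function $f$ vanishing outside $Q$. Then $V_r^{(k)}(f^\e)-\mathring V_r^{(k)}(0)$ and $\OO^{(k)}_{j,r}(f^\e)$ converge as $\e\to0$. The limits do not depend on $\rho$ or on the approximation of $g$.
\end{lemma}

\begin{proof}
We use induction on $k$, for the twists $\vt$ and $0$ together. For $k\ge2$ the induction hypothesis gives
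\begin{equation}\label{rep}
V_r^{(k)}=\int_{s_0}^r\frac{ds}s\int\frac{dw}{s^2}\,P_{s,r}K_{s,w},\qquad
K_{s,w}\prec_{s,w}A:=\mu^ks^{k\sigma}.
\end{equation}
For $k=1$ the same holds by \eqref{VO}, with the $s$-integral replaced by evaluation at $s_0$. The functional $\mathring K_{s,w}$ is even. Let $u$ be the larger of $s$ and the distance from $w$ to the vortices. We claim that
\begin{equation}\label{claim}
P_{s,r}K_{s,w}-P_{s,r}\mathring K_{s,w}(0)\ \prec_{r,w}\ A\big[(s/r)^\ka+(s/u)^2\big].
\end{equation}

If $u\le2Rs$, this follows from (ii). Otherwise $\vt$ has a real lift on $B$, with $[\vt]_{s,w}\le C(s+s/u)$; near $\partial\Omega$ we take the lift that vanishes outside. Then $P_{s,r}K_{s,w}(\phi)=F(\psi)$, where $\psi=\phi+\vt$ and $F=P_{s,r}\mathring K_{s,w}$.

If $\bar B\subset\Omega$, split $\mathring K_{s,w}$ into its finitely many components of integer charge. They obey the same bound, being averages over real constant shifts. This gives $F=F_0+F_1$, where $F_0$ has charge zero and $F_1$ collects the other charges. If $\bar B\not\subset\Omega$, put $F_0=0$ and $F_1=F$; in this case $\ell=\ell(w)\le Cs$. In both cases $F_0$ and $F_1$ are even, and
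\[
F_0\prec_{s,w}A,\qquad F_1\prec_{s,w}A\,(s/\ell)^\ka .
\]
By evenness,
\begin{equation}\label{taylor}
F_i(\psi)-F_i(0)=\int_0^1(1-t)\,F_i''(t\psi)[\psi,\psi]\,dt .
\end{equation}

In $F_0$ we may replace $\psi$ by $\psi-\psi(w)$, and
\[
\|\psi-\psi(w)\|_{s,w}\le C\big[(s/r)^\alpha+s/u\big](1+[\phi]_{r,w}).
\]
Since $2\alpha=\ka$, \eqref{taylor} and (i) give the bound \eqref{claim} for $F_0$.

For $F_1$ there is nothing to prove if $\ell=r$. If $\ell<r$, then $\psi$ vanishes at a point within distance $\ell$ of $w$. Hence $\|\psi\|_{s,w}\le C(\ell/r)^\alpha(1+[\phi]_{r,w})$, and \eqref{taylor} supplies the missing factor $(\ell/r)^\ka$. This proves \eqref{claim}.

Integrate the bracket in \eqref{claim} against $dw/s^2$ over a set of diameter $Cr$. The result is at most $C(r/s)^\sigma+C\log(2r/s)\le C(r/s)^\sigma$. For $k\ge2$ we have $\int_0^rs^{k\sigma}(r/s)^\sigma ds/s\le Cr^{k\sigma}$, while for $k=1$ we have $s_0^\sigma(r/s_0)^\sigma=r^\sigma$. So such a set contributes $\prec\mu^kr^{k\sigma}$, on scale $r$, to $V_r^{(k)}-\mathring V_r^{(k)}(0)$. A derivative $\partial_{r,w}$ sees only one such set, and (i) gives the first bound in \eqref{b1}. Dividing $\Lambda$ into $Cr^{-2}$ such sets gives \eqref{b2}.

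In $(V_s^{(l)},\OO^{(k-l)}_{j,s})_s$ only $|w-x_j|\le Cs$ contributes, so this functional is $\prec_{s,x_j}\mu^ks^{k\sigma-\ka/4}$. Its charges lie in $\Z+\frac12$, and $\ell(x_j)=r$ for small $r_0$. By (iii), $P_{s,r}$ gains a factor $(s/r)^{\ka/4}$. Integration over $s$ gives the second bound in \eqref{b1}. The case $k=0$ is (iii) itself.

It remains to prove convergence. For $y\in Q$, both $\E\f^\e(y)^2+2\ka\log\bar\e$ and $\E\phi_r(y)^2$ have limits independent of $\rho$. Hence so does $\bar\e^{-\ka}\exp(-\frac12\E\zeta_{s_0,r}(y)^2)$. This settles $\OO_{j,r}^{(0)}$. It also settles
\[
V_r^{(1)}(f^\e)-\mathring V_r^{(1)}(0)=2\mu\int g_\e\,\bar\e^{-\ka}e^{-\E\zeta_{s_0,r}^2/2}\,\big(1-\cos(f^\e+\vt)\big)\,dy ,
\]
because the integrand is uniformly bounded, by \eqref{vari} and since $|f^\e+\vt|\le C\dist(\cdot,\Omega^c)^\alpha$ near the boundary.

At higher orders fix $s>0$. Once $\e<s$, both $\gamma_s$ and $\zeta_{s,r}$ are mollifications of fixed H\"older functions. By induction and Cauchy's formula, the integrands of the recursion converge. The bounds just proved dominate them.
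\end{proof}

\subsection{Proof of Theorem \ref{t3}}\label{s33}

Let $a=n\ka/4$ and $N>a+1$. Choose $k_0\ge2$ with $k_0\sigma\ge N+a+4$, and set
\[
U_s=\sum_{k=1}^{k_0}V_s^{(k)},\qquad \OO_s=\prod_{j=1}^n\sum_{k=0}^{k_0}\OO_{j,s}^{(k)} .
\]
At $s=s_0$ these equal $V(\cdot+\vt)$ and $\OO$. Take $r_0$ so small that no $\partial_{s,w}$ with $s\le r_0$ acts on two factors of $\OO_s$. The recursion then gives
\[
s\partial_sU_s=\tfrac12\Delta_sU_s-\tfrac12(U_s,U_s)_s+H_s,\qquad
s\partial_s\OO_s=\tfrac12\Delta_s\OO_s-(U_s,\OO_s)_s+H_s',
\]
where $H_s$ and $H_s'$ contain only brackets of total order greater than $k_0$.

Let $p\ge1$ bound all the polynomial degrees that Lemma \ref{l2} gives for these quantities, and put $\delta=\min(\sigma,1)/p$. For real $\phi$ with $s^\alpha|\phi|_\alpha\le s^{-\delta}$ we get
\begin{equation}\label{small}
|\partial_{s,w}U_s|\le C,\quad|\OO_s|\le Cs^{-a-1},\quad|H_s|\le Cs^{N+a+1},\quad|H'_s|\le Cs^N .
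\end{equation}
The constants are uniform for $\mu$ in bounded sets.

Fix $r\le r_0$ and $\theta\in[\frac14,\frac12]$, and let $\Gamma$ be the event $r^\alpha|\phi_r|_\alpha\le\theta r^{-\delta}$. We regard decreasing $s$ as time. Off $\Gamma$ put $\tau=r$. On $\Gamma$ let $\tau$ be the first $s\in[s_0,r]$ at which $s^\alpha|\phi_s|_\alpha=s^{-\delta}$. Let $G\subset\Gamma$ be the event that there is no such $s$. Below, $\OO$ and $V$ stand for $\OO(\f^\e)$ and $V(\f^\e+\vt)$.

\medskip\noindent{\it Small fields.}
Put $I_s=\int_s^rH_t(\phi_t)\,dt/t$. It\^o's formula gives
\[
e^{-V}=e^{-U_r(\phi_r)}\,\mathcal E\,e^{I_{s_0}},\qquad
\mathcal E=\exp\Big(-\int_{s_0}^r\!\!\int\partial_{s,w}U_s\,d\xi-\frac12\int_{s_0}^r(U_s,U_s)_s\frac{ds}s\Big).
\]
At fixed $\e$ the integrands are bounded, so $\mathcal E$ is a probability density given $\phi_r$. Under the new measure, Girsanov's theorem writes $\phi_s-\phi_r$ as a copy of $\zeta_{s,r}$ plus a drift. By \eqref{ker} and \eqref{small}, up to time $\tau$ the drift has H\"older seminorm at most $C\int_s^rt^{-\alpha}dt/t\le Cs^{-\alpha}$. On $\Gamma$, stopping therefore forces the Gaussian part to be large. By \eqref{tail}, the conditional probability that $\tau\in[s/2,s]$ is smaller than any power of $s$.

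Under the same measure, $\OO_s(\phi_s)e^{I_s}$ is a martingale plus a drift $e^{I_s}(\OO_sH_s-H_s')\,ds/s$. Before $\tau$ this drift is $O(s^N)ds/s$, and at $\tau$ the process is $O(\tau^{-a-1})$. Optional stopping gives
\begin{equation}\label{sf}
\E\big[1_G\,\OO e^{-V}\big]=\E\Big[1_\Gamma\,e^{-U_r(\phi_r)}\big(\OO_r(\phi_r)+O(r^N)\big)\Big].
\end{equation}

\medskip\noindent{\it Large fields.}
Let $c(s)$ be the expectation of $\OO$ in the untwisted model whose Gaussian field is $\zeta_{s_0,s}$. Let $b=\sup_{s\le r_0}s^ac(s)$, which is finite at fixed $\e$. Given the noise up to time $\tau$, the function $\phi_\tau+\vt$ acts as a twist. By Lemma \ref{l1}(b), the conditional interacting expectation of $\OO$ has modulus at most $c(\tau)$. By Lemma \ref{l1}(a), the bound \eqref{tail} applies to the measure with density $e^{-V}/Z(0)$. Summing over dyadic ranges of $\tau$,
\begin{equation}\label{lf}
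\big|\E[1_{G^c}\OO e^{-V}]\big|\le\E\big[1_{G^c}\,c(\tau)e^{-V}\big]\le C\,b\,r^NZ(0).
\end{equation}
For $n=0$ we have $b=1$, and \eqref{sf} and \eqref{lf} give, for small $r_0$,
\begin{equation}\label{Zs}
Z(0)=\big(1+O(r^N)\big)\,\E\big[1_\Gamma e^{-\mathring U_r}\big],\qquad
\E\big[1_\Gamma e^{-U_r}\big]\le2Z(\vt)\le2Z(0).
\end{equation}

To bound $b$ when $n>0$, observe that the whole argument applies to the model with $\vt=0$ and with $\phi_r$ replaced by zero. There \eqref{sf}--\eqref{Zs} and \eqref{b1} give $c(r)\le Cr^{-a}+Cbr^N$ for all $r\le r_0$. Thus $b\le C+Cbr_0^N$. After decreasing $r_0$ we obtain $b\le C$, uniformly in $\e$.

\medskip\noindent{\it Conclusion.}
We have shown that, uniformly in $\e<r$,
\begin{equation}\label{final}
\frac{\E[\OO e^{-V}]}{Z(0)}=
\frac{\E\big[1_\Gamma\,e^{-U_r(\phi_r)+\mathring U_r(0)}\,\OO_r(\phi_r)\big]}
{\E\big[1_\Gamma\,e^{-\mathring U_r(\phi_r)+\mathring U_r(0)}\big]}+O(r^{N-a-1}).
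\end{equation}
Fix $r$. As $\e\to0$ the field $\phi_r$ converges almost surely in $\alpha$-H\"older norm, since it is the mollification of a fixed field of higher regularity. Choose $\theta$ so that the threshold defining $\Gamma$ is not an atom of the limiting seminorm. By Lemma \ref{l2}, both integrands in \eqref{final} converge boundedly, and the denominator stays away from zero. Since $r$ is arbitrary, \eqref{ratio} converges, with the stated independence.

At fixed $r$, the quotient in \eqref{final} differs from its value at $\mu=0$ by at most $C_r\mu$. This gives continuity at $\mu=0$. Strict positivity for $n=0$ follows from \eqref{Zs} and \eqref{b2}. \qed

\section{The Schwinger functions}\label{s4}

From now on, omitting $\e$ or $Q$ means that the corresponding limit has been taken.

\subsection{Infinite volume limit}

By Theorem \ref{t3}, $W_Q$, $c_Q$ and $D_Q>0$ exist for every large square, and they satisfy the inequalities of Theorem \ref{t2}. Squares of all positions and orientations form a directed set under inclusion. Along it, $c_Q\ge0$ decreases and $D_Q\le1$ increases, so both converge. By \eqref{var}, $W_Q$ converges as well, and
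\begin{equation}\label{varinf}
|W-W_Q|\le(c_Q-c)+3c_Q(D-D_Q).
\end{equation}

Dilating $Q$, $\e$ and $X$ by $\ell$ multiplies $W$ and $c$ by $\ell^{-n\ka/4}$ and replaces $\mu$ by $\mu\ell^\sigma$. It multiplies $\Phi$ by $\ell^{-n/4\ka}$. Since $\ka+1/\ka=2(1+\eta)$, this is the scaling relation in item 3.

To prove \eqref{bound}, centre a square of side $\ell=\delta_X/2$ at each $x_j$. On the union of these squares the model factorizes for small $\e$. Theorem \ref{t2} and scaling give $|W|\le c\le(c_1\ell^{-\ka/4})^n$, where $c_1<\infty$ is the value of $c$ for one point at the centre of the unit square, at mass $\mu$.

Next, spread each $m_j$ uniformly on the circle of radius $\ell$ around $x_j$. A neutral distribution has nonnegative logarithmic energy, so
\[
\sum_{j<l}m_jm_l\log|x_j-x_l|\le-\frac n2\log\ell .
\]
Hence $|\Phi|\le\ell^{-n/4\ka}$, and item 1 is proved.

\subsection{Massless limit}

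Let $Q$ grow by dilation around a fixed centre. Cutting off $\Theta_X=O(1/|y|)$ at the scale of $Q$ shows that $\|\nabla h_Q\|_2\to0$. The maximum principle shows that $h_Q\to0$ uniformly. Also, $2\pi G_Q(x,y)+\log|x-y|$ is a divergent constant plus $o(1)$. At $\mu=0$ the integrals are Gaussian, so $D_Q\to1$, while $W_Q$ and $c_Q$ tend to $c^0$.

For $\mu>0$ monotonicity gives $c\ge c^0$, and \eqref{varinf} implies
\[
|W-W_Q|\le(c_Q-c^0)+3c_Q(1-D_Q).
\]
Let $\mu\to0$ at fixed $Q$, using Theorem \ref{t3}, and then let $Q$ grow. We obtain $W\to c^0$, which completes item 3.

\subsection{Nontriviality}

Consider a list made of one neutral pair of each chirality. By \eqref{S0}, $|S_0|$ is the modulus of the product of the two-point functions, times the modulus of a cross ratio raised to the power $(1/\ka-\ka)/2$. Two-point functions of opposite chiralities vanish. So $S_0$ violates Wick's rule if $\ka\ne1$. By item 3, $S_0$ is a scaling limit of $S_\mu$, so $S_\mu$ violates it too.

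Now let $\mu>0$, and for small $t>0$ take
\[
X_t=\big((0,1,1),\ (t,-1,1),\ (1,1,-1),\ (1+t,-1,-1)\big).
\]
By Theorem \ref{t2}, $|S_\mu(X_t)/S_0(X_t)|\le D(X_t)\,c(X_t)/c^0(X_t)$. Here $c^0(X_t)\sim t^{-\ka}$ as $t\to0$.

Bound $c(X_t)$ by its value in two squares of side $Lt$, centred at $0$ and $1$. After scaling, each square contributes $t^{-\ka/2}$ times the value of $c$ for two opposite charges at unit distance, in a square of side $L$, at mass $\mu t^\sigma$. This last factor tends to $1$ as $t\to0$ and then $L\to\infty$. Hence $\limsup_{t\to0}c(X_t)/c^0(X_t)\le1$. Appendix \ref{sB} shows that $\limsup_{t\to0}D(X_t)<1$. Therefore $S_\mu\ne S_0$, and item 4 is proved.

\appendix

\section{Osterwalder--Schrader axioms}\label{sA}

\subsection{Linear growth and clustering}

The functions $S_\mu$ are Borel, being iterated limits of continuous functions. Let $f$ be a Schwartz function that vanishes with all its derivatives at coinciding points. Taylor's formula gives
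\[
|f(X)|\le C^{k+n}\|f\|_{k+2n+1}\,\delta_X^k\,(1+|X|)^{-2n-1},
\]
where $\|f\|_k$ is the Schwartz norm of order $k$. Take $k=\lceil n(1+\eta)/2\rceil$. Then \eqref{bound} yields $|S_\mu(f)|\le C^n\|f\|_{Cn}$, which implies the linear growth condition of \cite{OS2}.

Let $Y_v$ be the translate of a list $Y$ by $v$. By \eqref{bound} and dominated convergence, clustering follows from
\begin{equation}\label{cl}
S_\mu(X,Y_v)\to S_\mu(X)S_\mu(Y)\qquad(|v|\to\infty).
\end{equation}
If $X$ and $Y$ have fermion numbers $M$ and $-M$ with $M\ne0$, then $\Phi=O(|v|^{-M^2/2\ka})$. Since $W$ stays bounded, \eqref{cl} holds.

If both lists are neutral, then $\Phi(X,Y_v)\to\Phi(X)\Phi(Y)$. Indeed the mixed pair factors tend to $1$, and the mixed sign $(-1)^{q(X)q(Y)}$ is compensated by $i^{q^2}$. It remains to show that $W$ factorizes.

Take large squares $Q_1\supset X$ and $Q_2\supset Y_v$, the second moving with $v$, and a square $Q$ containing both. We write $o(1)$ for errors that vanish when $\e\to0$, then $Q\uparrow\R^2$, then $|v|\to\infty$, and finally $Q_1,Q_2$ grow. The computations below are made at $\e>0$.

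Let $h_1,h_2$ be admissible for the two lists in $Q_1,Q_2$, and use $h=h_1+h_2$. As $|v|\to\infty$, the integral $\int\nabla h_1\cdot\nabla h_2$ tends to zero, and so does each $h_i$ at the points of the other list. Thus $W$, $c$ and $D$ factorize on $Q_1\cup Q_2$ up to $o(1)$. By \eqref{var} it is enough to prove
\begin{equation}\label{two}
c_Q(X,Y_v)\ge c_{Q_1}(X)c_{Q_2}(Y_v)-o(1),\qquad
D_Q(X,Y_v)\le D_{Q_1}(X)D_{Q_2}(Y_v)+o(1).
\end{equation}

\medskip\noindent{\it Order part.}
Let $Y_v^-$ be $Y_v$ with all the $e_j$ reversed. Lemma \ref{l1}(b) gives
\[
c_Q(X,Y_v)+c_Q(X,Y_v^-)\ge2c_Q(X)c_Q(Y_v).
\]
By Theorem \ref{t2}, $c_Q(X,Y_v^-)\le c_{Q_1}(X)c_{Q_2}(Y_v)$. The first half of \eqref{two} follows.

\medskip\noindent{\it Disorder part.}
Write $\f=\f_0+\f_1+\f_2$ with independent terms, where $\f_1$ and $\f_2$ are the Dirichlet fields of $Q_1$ and $Q_2$. For $k\in\Z$ define
\[
M_k(\f_0)=\frac{\E_{\f_1}\big[T_{kh_1}(\f)\,e^{-V(\f^\e+k(h_1^\e+\Theta_X))}\big]}{\E_{\f_1}\big[e^{-V(\f^\e)}\big]}
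=e^{\frac k\beta\f_0(\Delta h_1)-\frac{k^2}{2\beta}\|\nabla h_{Q_1}\|^2}\,
\frac{Z_1(\f_0^\e+k\vt_{Q_1})}{Z_1(\f_0^\e)} .
\]
Here $Z_1$ is the partition function of $\f_1$, with the interaction restricted to the $\e$-neighbourhood of $Q_1$. The mean $\la M_k\ra_0$ is the function $D_Q$ for the charges $km_j$. Hence $\la M_{\pm1}\ra_0=D_Q(X)$ and $\la M_3\ra_0\le1$.

Put $d=D_{Q_1}(X)$. By Theorems \ref{t2} and \ref{t3}, $d$ stays away from zero in our limits. Lemma \ref{l1}(d) gives $M_{k+1}M_{k-1}\ge d^2M_k^2$. Since $M_0=1$,
\[
M_1M_{-1}\ge d^2,\qquad M_1^3\le d^{-6}M_3 .
\]
The first inequality gives $(M_1-d)^2/M_1\le M_1+M_{-1}-2d$. The second gives $\la M_1(M_1-d)^2\ra_0\le d^{-6}+1$. By the Schwarz inequality,
\[
\la(M_1-d)^2\ra_0\le\big(2(D_Q(X)-d)\big)^{1/2}\,(d^{-6}+1)^{1/2}=o(1).
\]
The same holds for the variable $M_1'$ built from $Y_v$ and $Q_2$. By conditional independence,
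\[
D_Q(X,Y_v)=e^{-\beta^{-1}\int\nabla h_1\cdot\nabla h_2}\,\la M_1M_1'\ra_0 .
\]
This proves the second half of \eqref{two}.

\subsection{Antisymmetry, covariance and reflection positivity}

The factor $W$ is symmetric in the entries of $X$. Exchanging two neighbouring entries changes the sign of $\Phi$, through the pair phase if the chiralities agree and through the explicit sign if they differ. So $S_\mu$ is antisymmetric.

The function $W_{Q,\e}$ is unchanged if $Q$ and $X$ are translated or rotated together, because $\sum m_j=0$. Its limit does not depend on the squares, so $W$ is Euclidean invariant. A rotation by $\theta$ multiplies $\Phi$ by $\prod_je^{-i\omega_j\theta/2}$. This is the transformation law of a spinor.

For a list $X'$ of length $n'$ in the upper half plane, let $X'^*$ consist of the entries $(\bar x_l',-e_l',-m_l')$ in reversed order. Reflection positivity states that the kernel
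\begin{equation}\label{rp}
(X',X)\longmapsto\prod_{l=1}^{n'}(-i\omega_l')\;S_\mu(X'^*,X)
\end{equation}
is positive semidefinite on lists in the upper half plane. The constant phases disappear if each field component is multiplied by $e^{-i\pi\omega/4}$.

It suffices to treat finitely many lists. Positivity on compactly supported test functions then follows by sampling lists independently and letting the sample size grow, and \eqref{bound} extends it to all test functions. We may also assume that all the lists have the same fermion number $M$, since the kernel is block diagonal.

Take $Q$ symmetric, with upper half $Q_+$. Let $g_\e$ be the indicator of $\{|\operatorname{Im}y|>\e\}$; by Theorem \ref{t3} this does not change the limit. Fix a further point $p\in Q_+$ and set
\[
\Theta^0=M\big(\arg(\cdot-p)-\arg(\cdot-\bar p)\big),\qquad
\Theta^X=\Theta_X-M\arg(\cdot-p).
\]
The function $\Theta^0$ is even under reflection, and $\Theta_{(X'^*,X)}(y)=\Theta^0(y)+\Theta^X(y)+\Theta^{X'}(\bar y)$. Choose an even $h^0$ admissible for $\Theta^0$ in $Q$, and $h^X$ admissible for $\Theta^X$ in $Q_+$. In \eqref{W} we use
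\[
h(y)=h^0(y)+h^X(y)+h^{X'}(\bar y).
\]

Call a factor {\it split} if it has the form $\overline{F_{X'}(\f^*)}F_X(\f)$, where $\f^*$ is the reflected field and $F_X$ depends only on $\f$ in the closed upper half plane. By the Markov property the Dirichlet field is reflection positive, so the expectation of a split factor is a positive kernel. We check that all the factors in \eqref{rp} combine to a split one.

\medskip\noindent{\it Interaction.}
In the upper half plane $h^{X'}(\bar y)+\Theta^{X'}(\bar y)=0$, so the twist there depends only on $X$. The symmetric statement holds in the lower half plane. Thanks to $g_\e$, the factor $e^{-V}$ is split. So is $e^{\f(\Delta h)/\beta}$, because $\Delta h^X$ is supported in $Q_+$ and $\Delta h^0$ is even.

\medskip\noindent{\it Moduli.}
Let $\Theta_1,\Theta_2$ be the angles of two neutral systems of vortices, and suppose that $\Theta_1+h_1$ and $\Theta_2+h_2$ have disjoint supports. Each $\nabla\Theta_i$ is divergence free, hence orthogonal to gradients. Therefore
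\[
\int\nabla h_1\cdot\nabla h_2=-\int\nabla\Theta_1\cdot\nabla\Theta_2=2\pi\sum m\tilde m\log|x-\tilde x|,
\]
where the sum runs over vortices $(x,m)$ of the first system and $(\tilde x,\tilde m)$ of the second. Apply this to $h^X$ and the reflection of $h^{X'}$. The only part of $e^{-\|\nabla h\|^2/2\beta}$ that involves both lists is $\prod|\bar x_l'-x_j|^{m_jm_l'/2\ka}$. It cancels the mixed part of $|\Phi|$, and what remains is split.

\medskip\noindent{\it Phases.}
Let $\Arg$ take values in $(-\pi,0)$, and put $A_{lj}=\Arg(\bar x_l'-x_j)$. In the lower half plane
\[
h^X(y)=-\sum_jm_j\Arg(y-x_j)+M\Arg(y-p).
\]
Moreover $\Arg(\bar x_j-x_l')=-\pi-A_{lj}$. Hence $\OO(\f^\e+h^\e)$ is a split factor times
\[
\exp\Big(\frac i2\sum_{j,l}\big[e_jm_l'(\pi+A_{lj})+e_l'm_jA_{lj}\big]\Big).
\]
The terms containing $A_{lj}$ cancel the mixed phases of $\Phi$, leaving $i^{M\sum e_j}$. The factors of $\Phi$ internal to $X'^*$ are the complex conjugates of those internal to $X'$, times $(-1)^{n'(n'-1)/2}=i^{n'^2-n'}$.

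Put $b=\sum_{\omega_j=1}m_j$, and define $b'$ likewise. Then $\sum e_j=2b-M$, $q=b-b'$, and $n'\equiv M$ mod $2$. The mixed part of the explicit sign in \eqref{Phi} is $(-1)^{(M-b')b}$. The remaining phase is therefore
\[
i^{(b-b')^2}(-1)^{(M-b')b}\,i^{M(2b-M)}\,i^{n'^2-n'}
=i^{b^2}\,\overline{i^{b'^2}}\,(-1)^{b'}(-i)^{n'}
=i^{b^2}\,\overline{i^{b'^2}}\prod_l(i\omega_l').
\]
The last product cancels the prefactor in \eqref{rp}, and the rest is split. Positivity passes to the limits $\e\to0$ and $Q\uparrow\R^2$. This completes item 2.

\section{Second order computation of the disorder function}\label{sB}

We show that $\limsup_{t\to0}D(X_t)<1$ for $\mu>0$. Let $B$ be the unit disc centred at $10i$. By Theorem \ref{t2} and \eqref{WD}, $D_Q(X_t)$ is at most the limit of $Z(\vt_Q)/Z(0)$ computed with $g=1_B$ and with any mass $z\le\mu$.

In \S\ref{s3} we may now take $n=0$ and $\Lambda=B(10i,2)$. This disc is far from the vortices and from $\partial Q$, and $\vt_Q$ is uniformly Lipschitz on it. So all constants there are uniform in small $t$ and in large squares $Q$ centred at the origin.

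Use \eqref{final} with $r=z^{1/20}$ and $N=61$. By \eqref{b2}, on $\Gamma$ the term of order $k$ in either exponent is at most $C(zr^{-3})^k$. Expanding to second order in $z$ therefore leaves an error $C(zr^{-3})^3\le Cz^{5/2}$. By \eqref{b2} and \eqref{tail}, the indicator of $\Gamma$ can be dropped from the resulting polynomials within the same error. What remains is the second order Taylor polynomial of $Z(\vt_Q)/Z(0)$ itself.

In this polynomial, every term containing a Gaussian expectation of nonzero total charge vanishes as $\e\to0$ and $Q\uparrow\R^2$. The only other nonconstant term is
\[
-z^2\iint_{B^2}\big[1-\cos(\vt_Q(y)-\vt_Q(y'))\big]\,\bar\e^{-2\ka}\,\E e^{i\f^\e(y)-i\f^\e(y')}\,dy\,dy' .
\]
On $B$ the twist tends to $\Theta(y)=2\arg y-2\arg(y-1)$, which is not constant. Fatou's lemma gives
\[
\limsup_{t\to0}D(X_t)\le1-z^2\iint_{B^2}\frac{1-\cos(\Theta(y)-\Theta(y'))}{|y-y'|^{2\ka}}\,dy\,dy'+Cz^{5/2}.
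\]
The right hand side is smaller than $1$ for small $z$.

\end{document}
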